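\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}

\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}\newcommand{\fm}{\mathfrak m}
\newcommand{\bG}{\mathbf G}\newcommand{\bA}{\mathbb A}\newcommand{\bH}{\mathbb H}
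\newcommand{\bN}{\mathbb N}\newcommand{\bQ}{\mathbb Q}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\newcommand{\hU}{\widehat U}
\newcommand{\Dm}{\cD_{\mathrm{mot}}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\DR}{DR}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Fl}{Fl}\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Irreducible representations from local Shimura varieties]{Irreducible locally analytic representations from local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive $p$-adic group that acts on a basic local Shimura tower, and let $J$ be the inner form of $G$ that acts by Hecke correspondences. Let $\rho$ be an irreducible smooth representation of $J$. We show that the multiplicity space of $\rho$ in the rigid analytic functions on the tower is dual to an admissible locally analytic representation of $G$, which is topologically irreducible when the $L$-parameter of $\rho$ is supercuspidal. For arbitrary $\rho$ it has a unique irreducible quotient, and this quotient determines $\rho$.
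\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $F$ be a finite extension of $\bQ_p$, let $\bG$ be a connected reductive group over $F$, let $G=\bG(F)$ and let $\mu$ be a conjugacy class of minuscule cocharacters of $\bG$. We work over a finite extension $K$ of the completed maximal unramified extension of $F$ that splits $\bG$ and contains $\sqrt p$.

Each point of the analytic flag variety $\Fl_\mu$ defines a modification of the trivial $\bG$-bundle on the Fargues--Fontaine curve. The modified bundle is semistable on a non-empty $G$-stable open subspace $\Omega\subset\Fl_\mu$. There it is a form of one fixed bundle, whose automorphism group $J$ is the group of $F$-points of an inner form of $\bG$. This gives a $G$-equivariant $J$-torsor $\cM_\infty\to\Omega$. Its quotients $\cM_N$ by the compact open subgroups $N\leq J$ are rigid analytic varieties, \'etale over $\Omega$. They form a tower of basic local Shimura varieties, and every such tower arises in this way \cite[Lectures 23 and 24]{SW}.

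For $\bG=\GL_2$ and $\mu=(1,0)$ this is Drinfeld's tower over the $p$-adic upper half plane. Ardakov and Wadsley \cite{AW} studied the torsion equivariant line bundles with connection on that space, which include the line bundles cut out of the first covering. They proved that the global sections form a coadmissible module over the distribution algebra, and that this module is irreducible exactly when the connection is non-trivial. We prove an irreducibility theorem of this kind for every group and every level.

Let $\lambda$ be a dominant weight of $\bG_K$, let $V_\lambda$ be the corresponding algebraic representation, and let $\cE_\lambda$ be the irreducible equivariant vector bundle on $\Fl_\mu$ with global sections $V_\lambda$. Thus $\cE_0=\cO$. For an admissible smooth $K$-linear representation $\rho$ of $J$, consider the Fr\'echet space
\[M(\rho,\lambda):=\Hom_J\Big(\rho,\ \varinjlim_N H^0(\cM_N,\cE_\lambda)\Big).\]
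Let $D(G,K)$ be the locally $F$-analytic distribution algebra. We say that $\rho$ has \emph{supercuspidal parameter} if the semisimple $L$-parameters that \cite{FS} attaches to the irreducible constituents of $\rho\otimes\overline K$ factor through no proper Levi subgroup of the $L$-group. By \cite[Theorem 1.1]{Sch2} this does not depend on how $\overline K$ is identified with $\overline\bQ_\ell$.

\begin{MainThm}\label{ThmA}
Let $\rho$ be an irreducible admissible smooth representation of $J$ with supercuspidal parameter. Then $M(\rho,\lambda)$ is a topologically irreducible coadmissible $D(G,K)$-module for every dominant $\lambda$.
\end{MainThm}

Equivalently, the strong dual of $M(\rho,\lambda)$ is an irreducible admissible locally $F$-analytic representation of $G$. One may regard these representations as $p$-adic counterparts of the holomorphic discrete series. Some condition on $\rho$ is needed, because the functions on the upper half plane contain the constants. Without any condition we have the following.

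\begin{MainThm}\label{ThmB}
Let $\rho$ be any irreducible admissible smooth representation of $J$ and let $\lambda$ be dominant.
\begin{enumerate}[(a)]
\item $M(\rho,\lambda)$ is a non-zero coadmissible $D(G,K)$-module.
\item It has a smallest non-zero closed submodule $L(\rho,\lambda)$.
\item If $L(\rho,\lambda)\cong L(\rho',\lambda')$, then $\rho\cong\rho'$ and $\lambda=\lambda'$.
\end{enumerate}
\end{MainThm}

So the whole smooth dual of $J$ injects into the set of irreducible admissible locally analytic representations of $G$. Unlike the classical Jacquet--Langlands correspondence, this transfer is not confined to the discrete series. In the two best known towers our results read as follows.

\begin{MainCor}\label{CorC}
Let $\mathbf D$ be the central division algebra over $F$ of invariant $1/n$.
\begin{enumerate}[(a)]
\item For the Lubin--Tate tower, where $G=\mathbf D^\times$ and $J=\GL_n(F)$, the module $M(\rho,\lambda)$ is coadmissible and topologically irreducible for \emph{every} irreducible admissible $\rho$.
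\item For the Drinfeld tower, where $G=\GL_n(F)$ and $J=\mathbf D^\times$, the same holds for every absolutely irreducible $\rho$ whose Jacquet--Langlands transfer is supercuspidal.
\end{enumerate}
\end{MainCor}

Besides \cite{AW}, the closest earlier results are these. For Drinfeld's space itself the modules were described by Schneider--Teitelbaum \cite{STbv} and Orlik \cite{Orl}. For the Drinfeld tower of $\GL_2(\bQ_p)$, coadmissibility is due to Dospinescu--Le Bras \cite{DLB} and irreducibility to Colmez \cite{Col}; both use the $p$-adic local Langlands correspondence. For $\GL_2(F)$, coadmissibility at the first level was addressed in \cite{PSS}, and Qiu--Su \cite{QS}, following Pan \cite{Pan}, obtain admissibility results at higher levels from completed cohomology. The Lubin--Tate tower of height two is studied in \cite{LSW1}. Li, Su and Wu \cite{LSW2} prove duality theorems for Drinfeld spaces of any dimension and record that admissibility is not known in general. We know of no published irreducibility theorem for non-trivial coverings of dimension greater than one. We do not determine the length of $M(\rho,\lambda)$ when the parameter is not supercuspidal.

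\subsection{Summary of this paper}
The proof in \cite{AW} starts from explicit equations for the covering. No such equations are available in general. We use instead the fact that the local system attached to $\rho$ is pulled back from the stack $\Bun_\bG$ of \cite{FS}, together with Scholze's motivic version \cite{Sch1,Sch2} of the sheaf theory on that stack.

\subsubsection*{Chapter 2} We show that de Rham cohomology relative to the flag variety, with coefficients in a Banach space, is represented by a Berkovich motive. De Rham realisations of analytic motives are not new; see \cite{LBV,ABLRS,Aok}. We give a direct construction of the version we need, using the classical device of embedding into affine spaces.

\subsubsection*{Chapter 3} This chapter links $\Bun_\bG$ with locally analytic representations. Let $\bH$ be a small analytic open subgroup of $\bG$ and let $X$ be the flag variety. Lie algebra cohomology of $\cO(\bH)\ho\cO_X$ is de Rham cohomology along the fibres of the map $\bH\times X\to X$, $(g,x)\mapsto g^{-1}x$. It is therefore computed by a motive. Theorem \ref{Transfer} uses this to turn two properties of sheaves on $\Bun_\bG$, suaveness and cleanness, into statements about coherent cohomology. These statements only hold for the part that is invariant under a compact group. That group action plays the role of the `secret action' of \cite[\S 5.1]{AW}.

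\subsubsection*{Chapter 4} We deduce coadmissibility from suaveness. Commutation with direct sums gives a Mittag-Leffler property, much as in \cite{Emm}. This replaces the quasi-compactness that is needed in the finiteness argument of Cartan--Serre and Kiehl \cite{Kie}.

\subsubsection*{Chapter 5} We compute Ardakov's localisation \cite{Ard} of $M(\rho,0)$ over $\Omega$ through Lie algebra homology, following the pattern of Hecht--Taylor \cite{HT}. The connectedness theorem of Gleason--Louren\c co \cite{GL} then shows that every proper quotient of $M(\rho,0)$ is supported on the complement of $\Omega$.

\subsubsection*{Chapter 6} We construct an extension by zero, in the form of a corepresentable functor. It produces the submodule $L(\rho,\lambda)$, which is thus an intermediate extension. In the clean case Serre duality rules out quotients supported on the complement of $\Omega$.

\subsection{Conventions and notation}\label{Conv}
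Analytic spaces are Berkovich spaces, and smooth and \'etale morphisms have no boundary \cite{Ber}. Sheaves are \'etale sheaves of $K$-vector spaces. For sums and products of vector bundles with Banach coefficients we compute cohomology with admissible affinoid coverings, as usual.

We use three standard facts about Fr\'echet spaces over $K$. Completed tensor product with a Banach space is exact. A continuous quasi-isomorphism of complexes induces homeomorphisms on cohomology. A countable inverse system with dense transition maps has vanishing $\varprojlim^1$.

We write:
\begin{itemize}
\item $\fg$ for the $K$-Lie algebra of the \emph{derived} group $\bG^{\rm der}$, $e$ for its dimension and $r$ for its rank;
\item $\fm$ for the ideal $Z(\fg)\cap\fg U(\fg)$ of the centre $Z(\fg)$ of $U(\fg)$, and $\Lambda^i:=\bigwedge^i(\fm/\fm^2)$;
\item $X$ for the \emph{full} analytic flag variety over $K$, $d$ for its dimension and $\omega$ for its canonical bundle;
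\item $U\subset X$ for the preimage of $\Omega$, and $Y_N:=\cM_N\times_\Omega U$.
\end{itemize}
The fibres of $Y_N\to\cM_N$ are flag varieties, so these two spaces have the same functions and the same geometric components.

Fix a Chevalley model over $K^\circ$ of the simply connected cover of $\bG^{\rm der}_K$, with Lie algebra $\fg_0$. The Weyl translates of its big cell give a finite covering of $X$ by closed polydiscs, which we call \emph{charts}. Fix a compact open subgroup $H\leq\bG^{\rm der}(F)$ that lifts to the first congruence subgroup of the model. It preserves $\fg_0$ and each chart. By \cite[\S 6.2 and Theorem 6.5.1]{Ard} there is a Fr\'echet--Stein presentation
\[D:=D(H,K)=\varprojlim_n D_n,\qquad D_n=\hU_n\rtimes_{H_n}H,\qquad \hU_n=\widehat{U(p^n\fg_0)}_K.\]
Here the $H_n$ are open normal subgroups of $H$ with trivial intersection, and $D_n$ is a crossed product of $\hU_n$ with $H/H_n$. For a coadmissible $D$-module $Q$ we put $Q_n:=D_n\otimes_DQ$. We use \cite[\S 3]{ST} freely.

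\textbf{From now on $\rho$ and $\sigma$ denote non-zero admissible smooth representations of $J$ of finite length.} We write $\rho^\vee$ for the smooth dual, $\cL_\rho$ for the $G$-equivariant sheaf on $U$ attached to $\rho$ by the $J$-torsor, and
\[\cN_\rho:=\sHom(\cL_\rho,\cO_U),\qquad M(\rho):=\cN_\rho(U)=M(\rho,0).\]
The common centre of $G$ and $J$ acts on $\cM_\infty$ in the same way through both groups, up to inversion. So some torsion-free compact open subgroup $Z_0$ of the centre acts trivially on $\cL_\rho$ and $\cL_{\rho^\vee}$. The group $H\times Z_0$ is open in $G$.

\section{Relative de Rham cohomology as a motive}

\subsection{Berkovich motives}\label{Motives}
For an arc-stack $S$, let $\Dm(S)$ be the category of motivic sheaves of \cite{Sch1}, with coefficients in the abstract field $K$. A Banach ring $R$ is \emph{strictly totally disconnected} if it is uniform, its Berkovich spectrum $\Sp R$ is profinite, and its residue fields are algebraically closed and non-discrete. We use the following results of \cite{Sch1}; see \S 4 there for (a) and (b), and \S 1 and \S 12 for the rest.
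\begin{enumerate}[(a)]
\item \emph{Finitary} arc-sheaves of complexes on $S$ are the same as functors on strictly totally disconnected rings over $S$ that commute with finite products and filtered colimits. Isomorphisms between them are detected on algebraically closed fields.
\item A bounded below finitary sheaf commutes with all filtered colimits of Banach rings.
\item The \emph{effective motives} are the finitary sheaves that take the same value on $Y$ and on the unit ball $\mathbb B_Y$, for all $Y$ over $S$. They form a full subcategory of $\Dm(S)$.
\item $\Dm$ has six operations, and smooth maps are cohomologically smooth. It is invariant under tilting, so it applies to $K$-analytic spaces and to the v-stacks of \cite{FS} together.
\item If $S$ is a $K$-affinoid then the unit of $\Dm(S)$ is compact.
\end{enumerate}

For an analytic space $W$, let $\nu$ be the morphism from its arc-site to its \'etale site. If $\cG$ is a sheaf on $W$ and $R$ is strictly totally disconnected over $W$, then $(\nu^*\cG)(R)$ is the space of sections of a sheaf on $\Sp R$ whose stalks are the geometric stalks of $\cG$. In the other direction, if $E$ is finitary and bounded below, then (b) gives
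\begin{equation}\label{Stalk}(R\nu_*E)_w=E(C_w),\end{equation}
where $C_w$ is the completed algebraic closure of the residue field of $w\in W$.

\subsection{The construction}
Fix a vector bundle $\cE$ on $X$ and a $K$-Banach space $P$. For a smooth morphism $a:W\to X$ put
\[\DR_W:=P\ho(\Omega^\bullet_{W/X}\otimes a^*\cE).\]
Integration in the last variable shows that $\DR_V(V)\to\DR_{V\times B}(V\times B)$ is a quasi-isomorphism for every open disc $B$. We refer to this as the Poincar\'e lemma.

Let $C$ be a complete algebraically closed extension of $K$, let $x\in X(C)$ and let $I\to C$ be a map of sets. Each finite subset $I_0\subset I$ gives a $C$-point of $X\times\bA^{I_0}$. The \'etale neighbourhoods $V$ of all these points form a cofiltered system, and we call them \emph{$I$-neighbourhoods}. Put
\[E(x,I):=\varinjlim_V\DR_V(V).\]
Let $C_I\subset C$ be the smallest complete algebraically closed subfield containing the residue field of $x$ and the image of $I$. It is the completed colimit of the rings of functions on affinoid neighbourhoods of the base points of the $V$.

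\begin{lem}\label{Indep}
A map $I\to I'$ of sets over $C$ with $C_I=C_{I'}$ induces a quasi-isomorphism $E(x,I)\to E(x,I')$.
\end{lem}
\begin{proof}
Factor the map as $I\to I\sqcup I'\to I'$. The second arrow has an injective section, so it is enough to treat inclusions. By passing to filtered colimits we may assume that $I'=I\sqcup\{t\}$, where we also write $t$ for the image of this element in $C_I$.

Let $V'\to X\times\bA^{I_0}\times\bA^1$ be an $I'$-neighbourhood. Its fibre over the $C_I$-point of $X\times\bA^{I_0}$ is \'etale over $\bA^1_{C_I}$ and has a rational base point above $t$. So it has a section through that point over a closed disc $|T-t|\leq\epsilon$, with $\epsilon\in|K^\times|$. Choose an $I$-neighbourhood $V$ and a function $f\in\cO(V)$ whose value at the base point is at distance less than $\epsilon$ from $t$. The algebra of the closed disc is the completed colimit of the algebras of the discs $|T-f|\leq\epsilon$ over the affinoid neighbourhoods above. Since $V'$ is \'etale, the section extends over $\{|T-f|\leq\epsilon\}\subset V\times\bA^1$ after shrinking $V$.

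Hence the spaces $\{|T-f|<\epsilon\}\subset V\times\bA^1$ are cofinal among $I'$-neighbourhoods. Each is the product of $V$ with an open disc, so the Poincar\'e lemma applies.
\end{proof}

\begin{thm}\label{DRmotive}
There is an effective motive $E=E(P,\cE)$ on $X$ with the following property. For every smooth $a:W\to X$ and every sheaf $\cG$ on $W$, the arc-sheaf $\nu^*\cG\otimes a^*E$ is an effective motive, and
\[R\nu_*(\nu^*\cG\otimes a^*E)\cong\cG\otimes_K\DR_W\]
naturally in $W$ and $\cG$.
\end{thm}
\begin{proof}
For $R$ strictly totally disconnected over $X$, put
\[E(R):=\varinjlim_{I_0\to R}(\nu^*\DR_{X\times\bA^{I_0}})(R).\]
The colimit runs over the filtered category of finite sets with a map to $R$, and $\nu^*$ is applied termwise. This is functorial in $R$. It is the complex of sections of a complex of sheaves on $\Sp R$ whose stalk at $y$ is $E(y,R)$, where $R$ maps to the residue field at $y$. Taking sections over a profinite set is exact, so we can argue on stalks.

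Lemma \ref{Indep} shows that $E$ commutes with finite products. If $R$ is the completion of a filtered colimit $\varinjlim R_i$, then $\Sp R=\varprojlim\Sp R_i$, and $\varinjlim E(R_i)$ is the complex of sections of a complex with stalks $E(y,\varinjlim R_i)$. Since $\varinjlim R_i$ is dense in $R$, Lemma \ref{Indep} shows that $E$ commutes with filtered colimits too. So $E$ is a finitary arc-sheaf, and it is bounded below.

For $R$ over $W$ define $E_W(R)$ in the same way, using $W\times\bA^{I_0}$. There are natural maps
\[\nu^*\DR_W\longrightarrow E_W\longleftarrow a^*E.\]
Locally $W$ is \'etale over $X\times\bA^{S}$ for a finite set $S$. On stalks these maps are then $E(y,S)\to E(y,S\sqcup R)\leftarrow E(y,R)$. By Lemma \ref{Indep} the second is always a quasi-isomorphism, and the first is one when $R=C_w$ for a point $w\in W$. The formula for $R\nu_*$ now follows from (\ref{Stalk}).

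It remains to prove ball-invariance. The functor $R\mapsto E(\mathbb B_R)$ is finitary by \S\ref{Motives}(b), so we may assume that $R=C$ is an algebraically closed field. Take $I=C$. By \S\ref{Motives}(b) again,
\[E(C)=\varinjlim_VR\Gamma(V,E),\qquad E(\mathbb B_C)=\varinjlim_{V,\,\epsilon>0}R\Gamma(V\times\{|T|<1+\epsilon\},E),\]
where $V$ runs over the Stein $I$-neighbourhoods. By the previous paragraph the terms are de Rham complexes, so the two colimits agree by the Poincar\'e lemma. The same holds for $\nu^*\cG\otimes a^*E$, because its restriction to $\mathbb B_C$ is a direct sum of copies of $E$.
\end{proof}

\section{From sheaves on $\Bun_\bG$ to analytic representations}

\subsection{Suaveness and cleanness}\label{Bun}
Let $j:[*/J]\hookrightarrow\Bun_\bG$ be the open stratum whose preimage in $X$ is $U$. We view $\rho$ as a motive on $[*/J]$. The pullback of $j_!\rho$ to $X$ is $\nu^*\cF_\rho$, where $\cF_\rho$ is the extension by zero of $\cL_\rho$. We use the following results of \cite{Sch2}.
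\begin{enumerate}[(a)]
\item The Beauville--Laszlo map $[\Fl_\mu/G]\to\Bun_\bG\times\operatorname{Spd}K$ is cohomologically smooth. So is $\Bun_\bG\to *$, and its dualising complex is trivial (Proposition 2.6 and its proof).
\item $\Dm(\Bun_\bG)$ is glued from the categories of the strata. The category of the stratum $b$ consists of the smooth representations of $G_b(F)$ with coefficients in $\Dm(*)$ (Theorem 3.1(i),(ii)).
\item An object whose restrictions to all strata are admissible is suave over $*$ (Theorem 3.1(v)).
\item The spectral Bernstein centre over $\bQ(\sqrt p)$ acts by $\Dm(*)$-linear endomorphisms of the identity functor of $\Dm(\Bun_\bG)$, compatibly with its $\ell$-adic action from \cite{FS} (\S 6).
\end{enumerate}
In \cite{Sch2} the coefficient ring is $\mathbb Z[1/p]$, or a small extension of it. Statements (a), (b) and (d) pass to $K$ by extension of scalars, and so do the description of compact objects and their duality in parts (iii) and (iv) of Theorem 3.1 there. Statement (c) is deduced from those parts as in \cite[\S V.7]{FS}, for any coefficient ring.

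By (c), $j_!\sigma$ is suave, and its dual is $j_*\sigma^\vee$. Suaveness is stable under base change \cite[\S 4.4]{HM}. Hence for every $E\in\Dm(X)$ the natural map
\begin{equation}\label{Suave}
j_*\sigma^\vee\boxtimes E\longrightarrow\sHom(\mathrm{pr}_1^*\,j_!\sigma,\ \mathrm{pr}_2^*E)
\end{equation}
is an isomorphism on $\Bun_\bG\times X$.

\begin{defn}
We say that $\rho$ is \emph{clean} if $j_!\rho\to j_*\rho$ becomes an isomorphism after pullback to $X$.
\end{defn}

If $U=X$ then every $\rho$ is clean. The next result is the motivic form of an argument from \cite[\S X.2]{FS}.

\begin{prop}\label{Clean}
If $\rho$ has supercuspidal parameter, then $\rho$ is clean.
\end{prop}
\begin{proof}
The supercuspidal parameters form a union of connected components of the moduli space of parameters \cite[\S X.2]{FS}. This union is stable under automorphisms of the coefficient field. So it defines an idempotent $z$ in the spectral Bernstein centre over $\bQ(\sqrt p)$, and $z$ splits $\Dm(\Bun_\bG)$ into a product of two categories.

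The action of $z$ on the smooth representations of $G_b(F)$ is given by an element of the ordinary Bernstein centre of that group, so it can be computed $\ell$-adically. It is the identity on $j_!\rho$ by hypothesis. If $b$ is not basic, every parameter attached to that stratum factors through a proper Levi subgroup \cite[Theorem IX.7.2]{FS}, so $z$ acts there by zero. By (b) and $\Dm(*)$-linearity, $z$ kills every object supported on the non-basic strata.

The summand $(1-z)j_*\rho$ has zero restriction to $[*/J]$, so its inclusion into $j_*\rho$ is zero by adjunction. Thus $z$ is the identity on $j_*\rho$, and hence on the cone of $j_!\rho\to j_*\rho$. Each component of $\Bun_\bG$ has only one basic point, so this cone is supported on non-basic strata. It is therefore zero.
\end{proof}

\subsection{The Laplacian}
For a profinite group $\Gamma$ with topological generators $h_1,\ldots,h_m$, put
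\[\Delta:=\sum_{i=1}^m(2-h_i-h_i^{-1})\in\mathbb Z[\Gamma].\]
On the regular representation of a finite quotient of $\Gamma$ over $\bQ$, the operator $\Delta$ is positive semidefinite and its kernel consists of the constants. So it is invertible on the functions of average zero. For a complex $N$ of abstract $K[\Gamma]$-modules we write
\[N^\Delta:=\operatorname{Cone}(\Delta:N\to N)[-1].\]
We use this in place of the invariants, because it is exact and requires no topology on $N$.

\begin{lem}\label{Laplace}
Let $\Gamma$ act on an arc-stack $W$ and let $\mathcal A,\mathcal B\in\Dm([W/\Gamma])$. There is a natural decomposition
\[\Hom_W(\mathcal A,\mathcal B)=\Hom_{[W/\Gamma]}(\mathcal A,\mathcal B)\oplus N,\]
where $\Delta$ is zero on the first summand and invertible on $N$.
\end{lem}
\begin{proof}
Let $f:W\to[W/\Gamma]$ be the quotient map. It is proper with profinite fibres, so $f_*f^*\mathcal B=C^\infty(\Gamma,\bQ)\otimes\mathcal B$ by the projection formula. The action of $\Gamma$ on $\Hom_W(\mathcal A,\mathcal B)$ comes from its second translation action on $C^\infty(\Gamma,\bQ)$. Now split this space into the constants and the functions of average zero.
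\end{proof}

\textbf{From now on $\Delta$ is formed with fixed topological generators of $H$.}

\subsection{Analytic coefficients}
\begin{defn}
An \emph{analytic representation} of $H$ is a $K$-Banach space $P$ with actions of $H$ and $\fg$ by bounded operators, such that $\exp(\xi)\in H$ acts as $\sum\xi^k/k!$ for all small $\xi\in\Lie(H)$.
\end{defn}

Every finitely generated $D_n$-module is an example. Let $P$ be analytic and let $\cE$ be a $\bG$-equivariant line bundle on $X$. The Chevalley--Eilenberg complex for the diagonal action,
\[\cC(P,\cE):=C^\bullet(\fg,P\ho\cE),\]
is a complex of $H$-equivariant sheaves on $X$. For any such complex $\cS$ put
\[A_\sigma(\cS):=R\Gamma_c(U,\cL_{\sigma^\vee}\otimes_K\cS)^\Delta,\qquad B_\sigma(\cS):=R\Hom_U(\cL_\sigma,\cS)^\Delta.\]
The pairing of $\sigma$ with $\sigma^\vee$ gives a natural map $A_\sigma(\cS)\to B_\sigma(\cS)$.

\begin{thm}\label{Transfer}
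Let $\cC=\cC(P,\cE)$.
\begin{enumerate}[(a)]
\item The map $\bigoplus_\bN B_\sigma(\cC)\to B_\sigma(\bigoplus_\bN\cC)$ is a quasi-isomorphism.
\item If $\sigma^\vee$ is clean, then $A_\sigma(\cC)\to B_\sigma(\cC)$ is a quasi-isomorphism.
\end{enumerate}
\end{thm}
\begin{proof}
Give $\fg$ the norm with unit ball $\fg_0$. For small $s>0$,
\[\bH_s:=H\cdot\exp\{|\xi|<s\}\]
is an open subgroup of the analytification of $\bG^{\rm der}_K$. It is a finite disjoint union of open polydiscs, and it acts analytically on $P$. Choose small $0<s_0<s_1$ such that the set $\pi_0$ of its components is the same for all $s\in(s_0,s_1]$. Let $\bH_s$ act diagonally on $W_s:=\bH_s\times X$, and define
\[q,a:W_s\to X,\qquad q(g,x)=x,\qquad a(g,x)=g^{-1}x.\]
Then $q$ is equivariant and $a$ is an $\bH_s$-torsor. For a complex $\cK$ of $H$-equivariant sheaves on $W_{s_1}$ put
\[A^\dagger(\cK):=\varinjlim_{s>s_0}R\Gamma(W_s,q^*\cF_{\sigma^\vee}\otimes\cK)^\Delta,\qquad B^\dagger(\cK):=\varinjlim_{s>s_0}R\Hom_{W_s}(q^*\cF_\sigma,\cK)^\Delta.\]
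Call $\cK$ \emph{good} if it satisfies the analogues of (a) and (b) for $A^\dagger$ and $B^\dagger$. Extensions of good complexes are good.

\emph{Step 1. For every Banach space $P'$, the complex $P'\ho(\Omega^\bullet_a\otimes a^*\cE)$ of forms relative to $a$ is good.} Here $H$ acts through $W_s$ only. Let $\Gamma:=H\times Z_0$, where $Z_0$ is chosen for $\sigma$ and acts trivially on $W_s$. Put $Z_s:=[W_s/\Gamma]$. The map $(q,a):W_s\to X\times X$ is smooth, because $\bG^{\rm der}$ is transitive on $X$. The map $[X/\Gamma]\to[\Fl_\mu/G]$ is a flag bundle followed by an \'etale map. By \S\ref{Bun}(a), the composite
\[Z_s\longrightarrow[X/\Gamma]\times_KX\longrightarrow\Bun_\bG\times X\]
is cohomologically smooth. Pullback along such a map commutes with $\sHom$ \cite[\S 4.5]{HM}. Omitting the pullback from $\Bun_\bG$ from the notation, we deduce from (\ref{Suave}) that
\begin{equation}\label{OnZ}
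R\Gamma(Z_s,\ j_*\sigma^\vee\otimes a^*E)\cong R\Hom_{Z_s}(j_!\sigma,\ a^*E)\qquad\text{for all }E\in\Dm(X).
\end{equation}

The functor $\varinjlim_sR\Gamma(W_s,-)$ commutes with direct sums of motives. Indeed, the $W_s$ can be interlaced with finite unions of affinoids, to which \S\ref{Motives}(e) applies. By Lemma \ref{Laplace} the same is true of its summand $\varinjlim_sR\Gamma(Z_s,-)$. So the colimit over $s$ of the right side of (\ref{OnZ}) commutes with direct sums in $E$. If $\sigma^\vee$ is clean, we may also replace $j_*$ by $j_!$ on the left side.

Now replace $Z_s$ by $W_s$ in these two statements. By Lemma \ref{Laplace}, the resulting maps are still bijective on the kernel and on the cokernel of the Laplacian of $\Gamma$ in each degree. This Laplacian may be taken to act as $\Delta$, since $Z_0$ acts trivially. Finally take $E=E(P',\cE)$ and apply Theorem \ref{DRmotive} with $\cG=K$, $\bigoplus_\bN K$ and $q^*\cF_{\sigma^\vee}$.

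\emph{Step 2. Descent along $q$.} Let $\cK^\bullet:=P\ho(\Omega^\bullet_q\otimes q^*\cE)$ be the complex of forms relative to $q$, with the diagonal action of $\bH_s$. Acting by $g$ at the point $(g,x)$ gives an equivariant isomorphism
\[P_i\ho a^*\cE\cong\cK^i,\qquad P_i:=P\otimes\textstyle\bigwedge^i\fg^*,\]
where the group acts trivially on $P_i$. This is where we use that $P$ is analytic. Since $a$ is a torsor, $\cO\otimes\fg$ is its relative tangent bundle. Therefore
\[C^\bullet(\fg,\cK^i)\cong P_i\ho(\Omega_a^\bullet\otimes a^*\cE).\]
This is good by Step 1. Hence the total complex $\cK$ of $C^\bullet(\fg,\cK^\bullet)$ is good.

Let $\cG$ be a sheaf on $X$. Theorem \ref{DRmotive}, applied to $q$, identifies $q^*\cG\otimes\cK^\bullet$ with $R\nu_*$ of the pullback of the effective motive $\nu^*\cG\otimes E(P,\cE)$. Each component of $\bH_s$ is an increasing union of closed polydiscs, so ball-invariance gives $Rq_*(q^*\cG\otimes\cK^\bullet)=\cG\otimes(P\ho\cE)\otimes K^{\pi_0}$. Applying $C^\bullet(\fg,-)$ we get
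\[Rq_*(q^*\cG\otimes\cK)=\cG\otimes\cC\otimes K^{\pi_0}.\]
Take $\cG=K$, $\bigoplus_\bN K$ and $\cF_{\sigma^\vee}$. By adjunction, the goodness of $\cK$ says that (a) and (b) hold for $\cC\otimes K^{\pi_0}$. This complex has $\cC$ as an $H$-equivariant direct summand.
\end{proof}

Motives are not used after this point.

\section{Coadmissibility}

\subsection{\v Cech complexes}\label{Cech}
Call an affinoid $V\subset U$ \emph{small} if it lifts to $Y_N$ for some compact open $N\leq J$. Every point of $U$ has a small neighbourhood. Indeed, the Galois group of its residue field has compact image in $J$. If $N$ contains this image, then $Y_N\to U$ has a local section by \cite[Theorem 3.4.1]{Ber}.

Let $V$ be small. The restriction $\rho|_N$ is a countable direct sum of finite-dimensional representations with finite image. Correspondingly
\begin{equation}\label{Product}
\cN_\rho|_V=\prod_\tau\cV_\tau,\qquad(\cL_{\rho^\vee}\otimes\cO)|_V=\bigoplus_\tau\cV_\tau,
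\end{equation}
where the $\cV_\tau$ are vector bundles with flat connection.

An open subgroup of $H$ preserves the lift of $V$, so it acts on the finite \'etale coverings $V'\to V$ that trivialise the $\cV_\tau$. The action on $\cO(V')$ is analytic. Indeed it is continuous, and $\cO(V')$ is topologically finitely generated, so each element $h$ near $1$ acts as the exponential of a derivation. By \'etaleness this derivation is the lift of the vector field $\log h\in\fg$.

The space $U$ is locally compact and metrisable, and $H$ is compact. So we can choose a countable, locally finite, $H$-stable family of pairs $V_i'\subset V_i$ of small affinoids, such that $V_i'$ lies in the interior of $V_i$ and the interiors of the $V_i'$ cover $U$. Let $C^\bullet$ be the \v Cech complex of $\cN_\rho\otimes\cE$ for either covering. It computes
\[M^i(\rho,\cE):=H^i(U,\cN_\rho\otimes\cE),\]
which vanishes for $i>d$. Its terms are countable inverse limits of analytic representations of $H$, so they are Fr\'echet $D$-modules. By (\ref{Product}) and Tate acyclicity,
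\begin{equation}\label{Model}
B_\rho(\cC(P,\cE))\cong C^\bullet(\fg,P\ho C^\bullet)^\Delta.
\end{equation}
We write $K_n(\rho,\cE)$, or just $K_n$, for the right side when $P=D_n$ with the left regular action. It is a complex of Fr\'echet \emph{right} $D_n$-modules.

\subsection{Finiteness at one level}
Let $R=\hU_n$. Its unit ball $R^\circ$ is Noetherian. Banach $R$-modules will have $R^\circ$-stable unit balls. A continuous $R$-linear map $v:N\to N'$ is \emph{compact} if the image of $N^\circ$ in $N'/p^mN'^\circ$ is finitely generated over $R^\circ$ for every $m$. Since $R^\circ$ is Noetherian, a compact map restricts to a compact map between closed submodules. We recall the lemma of Schwartz and Kiehl.

\begin{lem}\label{Schwartz}
Let $u:N_1\to N$ and $v:N_2\to N$ be continuous maps of Banach $R$-modules. If $v$ is compact and $N=u(N_1)+v(N_2)$, then $N/u(N_1)$ is finitely generated.
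\end{lem}
\begin{proof}
By the open mapping theorem we can rescale so that $N^\circ\subset u(N_1^\circ)+v(N_2^\circ)$. By compactness there are $x_1,\ldots,x_m\in N$ with $N^\circ\subset u(N_1^\circ)+\sum x_iR^\circ+pN^\circ$. Successive approximation removes the last term.
\end{proof}

\begin{prop}\label{FinGen}
Each $H^i(K_n)$ is a finitely generated $D_n$-module, and its quotient topology is Hausdorff.
\end{prop}
\begin{proof}
Let $N^\bullet$ and $N'^\bullet$ be the models of $K_n$ given by the coverings $(V_i)$ and $(V_i')$, with differential $\partial$. Restriction is a quasi-isomorphism $v:N^\bullet\to N'^\bullet$. Choose a decomposition (\ref{Product}) over each finite intersection of the $V_i$, and use it over the corresponding intersection of the $V_i'$ as well. Then
\[N^i=\prod_{\alpha\in\bN}N^i_\alpha,\qquad N'^i=\prod_{\alpha\in\bN}N'^i_\alpha.\]
Each factor is the completed tensor product of $D_n$ with the sections of a vector bundle on an affinoid. The map $v$ is a product of compact maps $N^i_\alpha\to N'^i_\alpha$, because it restricts sections from an affinoid to an affinoid in its interior. Write $F^l$ for the product over $\alpha\geq l$. Each coordinate of $\partial c$ involves only finitely many coordinates of $c$. So for each $l$ there is $l'$ with $\partial F^{l'}\subset F^l$.

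We claim that in each degree of $N'^\bullet$,
\begin{equation}\label{ML}
\text{for every $k$ there is $l$ such that }\ \ker\partial\cap F^l\subset\partial F^k.
\end{equation}
Affinoids are quasi-compact, so $B_\rho(\bigoplus_\bN\cC(D_n,\cE))$ is computed by the complex with terms $\prod_\alpha\bigoplus_\bN N'^i_\alpha$. Its elements are the sequences in $N'^i$ that eventually lie in each $F^l$. If (\ref{ML}) fails for $k$, choose cocycles $z_m\in F^m$ outside $\partial F^k$. The sequence $(z_m)$ is a cocycle of this complex. By Theorem \ref{Transfer}(a) it differs from a coboundary $(\partial y_m)$ in only finitely many places. But $y_m\in F^k$ for large $m$, which is a contradiction.

Fix $i$. Using (\ref{ML}) twice, choose $k$ such that every cocycle in $F^kN'^i$ is a coboundary, and then $l$ such that every cocycle in $F^lN'^{i+1}$ lies in $\partial F^kN'^i$. Choose $l'\geq k$ and $l''$ such that $\partial F^{l'}\subset F^l$ in degree $i$ and $\partial F^{l''}\subset F^{l'}$ in degree $i-1$, for both complexes. Consider the Banach module
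\[Z':=\ker\big(\partial:N'^i/F^{l'}\to N'^{i+1}/F^l\big),\]
and define $Z$ from $N^\bullet$ in the same way. The map $v:Z\to Z'$ is compact.

By the choice of $l$, every element of $Z'$ is congruent modulo $F^k$ to a cocycle. By the choice of $k$, the class of this cocycle is well defined. We obtain a linear map $\theta:Z'\to H^i(N'^\bullet)$. Its kernel is the image of the map of Banach modules
\[u=(\partial,1):\ (N'^{i-1}/F^{l''})\oplus\big(Z'\cap(F^k/F^{l'})\big)\longrightarrow Z'.\]
The composite $\theta v$ is surjective, because $v$ is a quasi-isomorphism. Hence $Z'=\operatorname{im}u+v(Z)$, and $H^i(N'^\bullet)=\operatorname{coker}u$ is finitely generated by Lemma \ref{Schwartz}.

Finally, choose a continuous linear surjection from $N'^{i-1}\oplus D_n^m$ onto the cocycles that extends $\partial$. It is open. The preimage of the coboundaries is the sum of $N'^{i-1}$ and a submodule of $D_n^m$, and is therefore closed. So the coboundaries are closed.
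\end{proof}

\subsection{Passage to the limit}
\begin{lem}\label{BaseChange}
For every Banach left $D_n$-module $P$ there is a natural isomorphism
\[K_n\otimes^{\mathbb L}_{D_n}P\cong B_\rho(\cC(P,\cE)).\]
\end{lem}
\begin{proof}
Replace $C^\bullet$ by its canonical truncation in degrees $\leq d$. Then $K_n$ is bounded, its terms have the form $N\ho D_n$ for Fr\'echet spaces $N$, and the right side of (\ref{Model}) is $K_n\ho_{D_n}P$. By Proposition \ref{FinGen} there is a quasi-isomorphism to $K_n$ from a bounded above complex of finitely generated free modules. Let $S^\bullet$ be its cone. We must show that $S^\bullet\ho_{D_n}P$ is exact.

The completed bar complex $S^i\ho D_n^{\widehat\otimes\bullet}\ho P$ resolves $S^i\ho_{D_n}P$, since $S^i$ has the form $N\ho D_n$. Each complex $S^\bullet\ho D_n^{\widehat\otimes m}\ho P$ is exact, since $S^\bullet$ is. The double complex is bounded above in both directions, so the claim follows.
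\end{proof}

\begin{thm}\label{Coad}
For every $i$ and every $\bG$-equivariant line bundle $\cE$, the $D$-module $M^i(\rho,\cE)$ is coadmissible, and its quotient topology is the canonical one. In particular the differentials of $C^\bullet$ have closed images.
\end{thm}
\begin{proof}
Lemma \ref{BaseChange} gives $K_{n+1}\otimes^{\mathbb L}_{D_{n+1}}D_n\cong K_n$. Since $D_n$ is flat over $D_{n+1}$, the finitely generated modules $H^i(K_n)$ define a coadmissible right $D$-module, and their $\varprojlim^1$ vanishes. Put
\[K_\infty:=\varprojlim K_n=C^\bullet(\fg,D\ho C^\bullet)^\Delta.\]
The transition maps have dense image in each degree, so $H^i(K_\infty)=\varprojlim H^i(K_n)$. This bijection is continuous and its target is Hausdorff by Proposition \ref{FinGen}. It is therefore a homeomorphism, by the open mapping theorem.

View $C^\bullet$ as a right module through $h\mapsto h^{-1}$. The map $h\otimes c\mapsto h^{-1}c$ from $D\ho C^\bullet$ to $C^\bullet$ is right $D$-linear and invariant under the diagonal action. As $\bigwedge^e\fg$ is the trivial representation, it induces a continuous $D$-linear map
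\[K_\infty\longrightarrow C^\bullet[-e]\oplus C^\bullet[-e-1].\]
It is enough to show that this is a quasi-isomorphism. The automorphism $h\otimes c\mapsto h\otimes h^{-1}c$ of $D\ho C^\bullet$ carries the diagonal action to the action on the first factor. This reduces us to the case $C^\bullet=K$. By \cite[Proposition 3.1]{STdual}, $C^\bullet(\fg,D)$ is a resolution of $D^\infty(H,K)[-e]$, where $D^\infty(H,K)=\varprojlim K[H/H_n]$. The element $\Delta$ is invertible on the augmentation ideal of this algebra, and the result follows.
\end{proof}

\section{Localisation}

\textbf{From now on all affinoids in $X$ are contained in a chart.} We arrange this for our coverings by intersecting their members with the charts.

\subsection{Localisation as Lie algebra homology}
Let $\mathsf C_0$ be the category of coadmissible $D$-modules killed by $\fm$. By \cite[Theorem 6.4.9]{Ard}, the functor $\Loc$ is an equivalence from $\mathsf C_0$ to the category of coadmissible $H$-equivariant $\cD$-modules on $X$. For an affinoid $V$ with stabiliser $H_V$, the functor $Q\mapsto\Loc(Q)(V)$ is exact and takes values in coadmissible modules over the completed skew-group algebra of $(V,H_V)$ \cite[Proposition 3.6.10 and Theorem 3.6.11]{Ard}.

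We make this explicit. Let $\fb$ be the kernel of $\cO_X\otimes\fg\to\cT_X$. It is a bundle of Lie algebras of rank $d+r$, and $\det\fb\cong\omega$ equivariantly. Since $V$ lies in a chart, $\cO(V)^\circ\otimes\fg_0$ maps onto a free lattice $\mathcal J$ in $\cT(V)$. For large $n$,
\[\mathcal A_n:=\cO(V)\ho\hU_n\]
is the completed enveloping algebra of the Lie--Rinehart algebra $\cO(V)^\circ\otimes p^n\fg_0$. Its quotient $\cD_n:=\mathcal A_n/\fb\mathcal A_n$ is the completed enveloping algebra of $p^n\mathcal J$. The completed skew-group algebra is $\varprojlim\cD_n\rtimes_{H_n}H_V$ \cite[Lemma 3.3.4]{Ard}. Hence
\[\Loc(Q)(V)=\varprojlim_n\ \cD_n\otimes_{\hU_n}Q_n,\]
and each functor $Q\mapsto\cD_n\otimes_{\hU_n}Q_n$ is exact on $\mathsf C_0$. Homology of $\fb$ will always be computed with the $\cO$-linear Chevalley--Eilenberg complex $C_\bullet(\fb,-)$.

\begin{prop}\label{Homology}
For $Q\in\mathsf C_0$ there are isomorphisms
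\[H_i(\fb,\cO(V)\ho Q)\cong\Loc(Q)(V)\otimes\Lambda^i.\]
They are natural in $Q$ and $V$, and compatible with the actions of $\cD$ and $H$.
\end{prop}
\begin{proof}
Put $\overline U_n:=\hU_n/\fm\hU_n$. We first show that $\Tor^{\overline U_n}_i(\cD_n,Q_n)=0$ for $i>0$. The image of $Q$ generates $Q_n$, so there is a map $(D/\fm D)^m\to Q$ that is surjective at level $n$. Its kernel lies in $\mathsf C_0$, and $D_n/\fm D_n$ is free over $\overline U_n$. Exactness gives the claim for $i=1$, and dimension shifting gives the rest.

The ring $\hU_n$ is flat over $U(\fg)$, which is free over the polynomial ring $Z(\fg)$ by Kostant's theorem. So $\Tor^{\hU_n}_i(\overline U_n,Q_n)=Q_n\otimes\Lambda^i$. By change of rings,
\[\Tor_i^{\hU_n}(\cD_n,Q_n)=(\cD_n\otimes_{\hU_n}Q_n)\otimes\Lambda^i.\]

The complex $C_\bullet(\fb,\cO(V)\otimes U(\fg))$ is exact in positive degrees, because its associated graded is a Koszul complex. The completion $\mathcal A_n$ is flat over $\cO(V)\otimes U(\fg)$, so $C_\bullet(\fb,\mathcal A_n)$ resolves $\cD_n$. For a finitely generated $\hU_n$-module $N$ we have $\mathcal A_n\otimes_{\hU_n}N=\cO(V)\ho N$, so the terms of this resolution are flat over $\hU_n$. Thus $H_i(\fb,\cO(V)\ho Q_n)$ is the Tor group above.

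Now pass to the limit over $n$. Both the complexes and their homology groups have dense transition maps, so no $\varprojlim^1$ terms appear. The action of $\cO(V)\otimes\fg$ on $C_\bullet(\fb,\mathcal A_n)$ lifts left multiplication on $\cD_n$, and every identification is canonical. This gives the compatibilities.
\end{proof}

\begin{cor}\label{Lowest}
Let $\cV$ be a vector bundle with flat connection on $V$ and let $Q\in\mathsf C_0$. Then $H^i(\fg,Q\ho(\cV\otimes\omega)(V))$ vanishes for $i<d$. For $i=d$ it is the space of horizontal sections of $\cV\otimes\Loc(Q)$ over $V$.
\end{cor}
\begin{proof}
Use the Hochschild--Serre spectral sequence for the ideal $\fb$ of the Lie algebroid $\cO\otimes\fg$. The ideal acts trivially on $\cV$ and through $\det\fb$ on $\omega$. By Poincar\'e duality for $\fb$ and Proposition \ref{Homology},
\[E_1^{a,b}=(\Omega^a_X\otimes\cV)(V)\otimes_{\cO(V)}\Loc(Q)(V)\otimes\Lambda^{d+r-b},\]
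with the de Rham differential. This vanishes for $b<d$. The space $\Lambda^r$ is a line, which we trivialise once and for all.
\end{proof}

\subsection{The localisation of $M(\rho)$}
Write $M^i(\rho):=M^i(\rho,\cO)$. These modules lie in $\mathsf C_0$ by Theorem \ref{Coad}, since $\fm$ acts by zero on every $\cD_X$-module.

\begin{thm}\label{LocM}
For every small affinoid $V$, multiplication $\cO(V)\ho M(\rho)\to\cN_\rho(V)$ induces an isomorphism $\Loc(M(\rho))(V)\cong\cN_\rho(V)$.
\end{thm}
\begin{proof}
We first show that for an affinoid $V'$ and a vector bundle $\cV$ with flat connection on $V'$, there are natural isomorphisms
\begin{equation}\label{Diagonal}
H_i(\fb,\cO(V)\ho\cV(V'))\cong\cV(V\cap V')\otimes\Lambda^i,
\end{equation}
given by multiplication when $i=0$. Choose affine open subschemes $S,S'$ of the algebraic flag variety that contain $V,V'$. By the Beilinson--Bernstein theorem \cite{BB}, $\cD(S)$ is flat over $U(\fg)/\fm U(\fg)$. The same theorem, applied to the direct image of $\cD_{S'}$, gives $\cD(S)\otimes_{U(\fg)}\cD(S')=\cD(S\cap S')$. Put $R:=\cO(S)\otimes_K\cD(S')$. As in Proposition \ref{Homology}, the complex $C_\bullet(\fb,R)$ of projective right $R$-modules has homology
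\[\Tor_i^{U(\fg)}(\cD(S),\cD(S'))=\cD(S\cap S')\otimes\Lambda^i.\]
Moreover $\cD(S\cap S')=\cO(S\cap S')\otimes^{\mathbb L}_{\cO(S\times S')}R$. The left $R$-module $N:=\cO(V)\ho\cV(V')$ is flat over $\cO(S\times S')$. Hence
\[\cD(S\cap S')\otimes_R^{\mathbb L}N=\cO(S\cap S')\otimes_{\cO(S\times S')}N=\cV(V\cap V').\]
Since $C_\bullet(\fb,N)=C_\bullet(\fb,R)\otimes_RN$, this proves (\ref{Diagonal}).

Now let $C^\bullet$ be the \v Cech complex of $\cN_\rho$ and consider the double complex $C_\bullet(\fb,\cO(V)\ho C^\bullet)$. Take $\fb$-homology first. By (\ref{Product}) and (\ref{Diagonal}) we get $\Lambda^i$ tensored with the \v Cech complex of $\cN_\rho$ for the induced covering of $V$. That complex resolves $\cN_\rho(V)$. So the total complex has no cohomology in positive degrees, and its $H^0$ is $\cN_\rho(V)$.

Take \v Cech cohomology first instead. The differentials of $C^\bullet$ have closed images, so Proposition \ref{Homology} gives a spectral sequence with
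\[E_2^{-i,t}=\Loc(M^t(\rho))(V)\otimes\Lambda^i.\]
If $t$ is the largest index with $\Loc(M^t(\rho))(V)\neq0$, then $E_2^{0,t}$ is the top non-zero cohomology of the total complex. Hence $t=0$ and $E_2^{0,0}=\cN_\rho(V)$.
\end{proof}

\subsection{Submodules}
Let $C$ be the completed algebraic closure of $K$.

\begin{lem}\label{Transitive}
$G$ acts transitively on the connected components of $Y_{N,C}$.
\end{lem}
\begin{proof}
The space $\cM_\infty$ is a $G$-torsor over a $p$-adic period domain \cite[Lecture 23]{SW}. This domain is geometrically connected by \cite[Theorem 1.1]{GL}, applied to the Weil restriction of $\bG$ to $\bQ_p$. A $G$-orbit of components of $\cM_{N,C}$ is open and closed. Its preimage in $\cM_{\infty,C}$ descends to an open and closed subset of the period domain, so it is everything.
\end{proof}

\begin{prop}\label{Full}
Let $L\subset M(\rho)$ be a closed $G$-stable subspace. Suppose that no non-zero vector of $\rho$ is killed by all elements of $L$. Then $\Loc(M(\rho)/L)|_U=0$.
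\end{prop}
\begin{proof}
Let $V$ be small. By Theorem \ref{LocM} and the open mapping theorem, $\Loc(M(\rho)/L)(V)$ is a Hausdorff quotient of $\cN_\rho(V)$ in which $\cO(V)L$ maps to zero. So it is enough to show that $\cO(V)L$ is dense in $\cN_\rho(V)$.

Lift $V$ to $Y_{N_0}$. For an open normal subgroup $N\leq N_0$, let $V_N\subset Y_N$ be the preimage of the lift. It is a Galois covering of $V$, and
\[\cN_\rho(V)=\varprojlim_N\Hom_{N_0}(\rho^N,\cO(V_N)).\]
We show that $L$ generates each term over $\cO(V)$. By faithful flatness, it is enough to show that $L$ generates $\Hom_K(\rho^N,\cO(V'))$ over $\cO(V')$ for each connected component $V'$ of $V_{N,C}$.

Since $L$ is $\fg$-stable and $\fg$ generates the tangent bundle, the submodule generated by $L$ is a subconnection of this trivial connection. As $V'$ is connected, it is spanned by constant sections. If it is proper, there is therefore a non-zero $v\in\rho^N\otimes C$ with $f(v)|_{V'}=0$ for all $f\in L$. By the identity theorem, all the functions $f(v)$ vanish on a connected component of $Y_{N,C}$. Since $L$ is $G$-stable, they vanish everywhere by Lemma \ref{Transitive}. Write $v=\sum c_iv_i$ with $v_i\in\rho^N$ and with the $c_i\in C$ linearly independent over $K$. Then $f(v_i)=0$ for all $f$ and $i$, contrary to the hypothesis.
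\end{proof}

\section{Irreducibility}

\subsection{Extension by zero}
For $Q\in\mathsf C_0$ put
\[\Phi(Q):=\ker\Big(\Delta\ \text{ on }\ \Hom_{\cD}\big(\cL_{\rho^\vee}\otimes\cO_U,\ \Loc(Q)|_U\big)\Big).\]
This depends only on $\Loc(Q)|_U$. By Theorem \ref{LocM}, the equivariant inclusion $\cL_{\rho^\vee}\otimes\cO_U\to\cN_\rho$ is a non-zero element of $\Phi(M(\rho))$. Put also
\[T(Q):=R\varprojlim_nB_{\rho^\vee}(\cC(Q_n,\omega)).\]

\begin{lem}\label{TPhi}
For $Q\in\mathsf C_0$ we have $H^iT(Q)=0$ for $i<d$, and $H^dT(Q)=\Phi(Q)$.
\end{lem}
\begin{proof}
Let $C^\bullet$ be the \v Cech complex of $\cN_{\rho^\vee}\otimes\omega$. By (\ref{Model}), $T(Q)=C^\bullet(\fg,Q\ho C^\bullet)^\Delta$. In the notation of (\ref{Product}), $\cN_{\rho^\vee}|_V$ is the product of the duals of the $\cV_\tau$. Apply Corollary \ref{Lowest} to each factor. Over a small affinoid $V$, the $\fg$-cohomology vanishes below degree $d$, and in degree $d$ it is $\Hom_\cD(\cL_{\rho^\vee}\otimes\cO_V,\Loc(Q)|_V)$. These groups form a sheaf. So $C^\bullet(\fg,Q\ho C^\bullet)$ is exact below degree $d$, and its $H^d$ is the group of sections of this sheaf over $U$. Now apply $(-)^\Delta$.
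\end{proof}

\begin{prop}\label{Corep}
There is a coadmissible $D$-module $E_!$ such that $\Phi(Q)\cong\Hom_D(E_!,Q)$ naturally in $Q\in\mathsf C_0$.
\end{prop}
\begin{proof}
Let $K_n:=K_n(\rho^\vee,\omega)$. Its cohomology is finitely generated and lies in a range of degrees independent of $n$. The graded ring of $\hU_n$ is a polynomial ring in $e$ variables over a Laurent polynomial ring, and $D_n$ is a crossed product of $\hU_n$ with a finite group in characteristic zero. So $D_n$ has global dimension at most $e+1$, and $K_n$ is perfect. Put
\[E_n:=R\Hom_{D_n}(K_n,D_n).\]
These complexes are bounded uniformly in $n$. Lemma \ref{BaseChange} gives
\[D_n\otimes_{D_{n+1}}E_{n+1}\cong E_n\qquad\text{and}\qquad B_{\rho^\vee}(\cC(Q_n,\omega))\cong R\Hom_{D_n}(E_n,Q_n).\]
In particular each $E^i:=\varprojlim_n H^i(E_n)$ is coadmissible. These modules are not all zero, because $T(M(\rho))\neq0$. Let $s$ be the largest index with $E^s\neq0$. Then
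\[H^iT(Q)=0\ \text{ for }i<-s,\qquad H^{-s}T(Q)=\Hom_D(E^s,Q).\]

Since $H^dT(M(\rho))\neq0$, we have $-s\leq d$. The sheaf $\cN_{\rho^\vee}\otimes\omega$ is a right $\cD$-module, so the central ideal $\fm$ kills the cohomology of $K_n$. Hence a power of $\fm$ kills $E^s$. Thus $Q:=E^s/\fm E^s$ is a non-zero object of $\mathsf C_0$ with $H^{-s}T(Q)\neq0$. Lemma \ref{TPhi} now gives $-s\geq d$. So $s=-d$, and we take $E_!:=E^{-d}$.
\end{proof}

\begin{thm}\label{Socle}
If $\rho$ is irreducible, then $M(\rho)$ has a smallest non-zero closed $G$-stable subspace $L(\rho)$. The topological $G$-module $L(\rho)$ determines $\rho$.
\end{thm}
\begin{proof}
Let $L\subset M(\rho)$ be closed, $G$-stable and non-zero. The vectors of $\rho$ killed by all elements of $L$ form a proper subrepresentation, which must be zero. Proposition \ref{Full} then gives $\Loc(L)|_U=\Loc(M(\rho))|_U$, so $\Phi(L)=\Phi(M(\rho))$. By Proposition \ref{Corep} there is a non-zero map $E_!\to M(\rho)$, and it factors through every such $L$. Hence the intersection $L(\rho)$ of all of them is non-zero.

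Suppose that $L(\rho)\cong L(\rho')$ with $\rho\not\cong\rho'$, and let $L\subset M(\rho\oplus\rho')$ be the graph of the isomorphism. The subrepresentation of $\rho\oplus\rho'$ killed by $L$ contains neither summand, so it is zero. By Proposition \ref{Full} and Theorem \ref{LocM}, $\Loc(L)|_U=\cN_\rho\oplus\cN_{\rho'}$. But $L\to M(\rho)$ is injective and $\Loc$ is exact, so the projection from this sheaf to $\cN_\rho$ is injective. This is absurd.
\end{proof}

\subsection{The clean case}
We need Serre duality with Banach coefficients.

\begin{lem}\label{Serre}
For every Banach space $P$, the pairing with values in $H^d(X,P\ho\omega)=P$ gives isomorphisms
\[H_c^{d-i}(U,\cL_\rho\otimes(P\ho\omega))\cong\Hom_{\rm cts}(M^i(\rho),P).\]
\end{lem}
\begin{proof}
Let $V\subset U$ be an open Stein subspace and let $\cV$ be a vector bundle on it. We claim that $R\Gamma_c(V,P\ho(\cV^\vee\otimes\omega))$ is $\Hom_{\rm cts}(\cV(V),P)$ placed in degree $d$. If $P$ is a complete discretely valued extension of $K$, this is Serre duality over that field \cite{vdP}. Since $K$ is discretely valued, every Banach space has an orthonormal basis for an equivalent norm. It is therefore a direct summand of such an extension, and the claim follows.

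Choose a countable locally finite covering of $U$ by open Stein subspaces that lift to some $Y_N$, so that (\ref{Product}) holds on each. Let $C^\bullet$ be the resulting \v Cech complex of $\cN_\rho$. The functor $R\Gamma_c$ commutes with direct sums, and $\Hom_{\rm cts}(-,P)$ turns products into direct sums. So the Mayer--Vietoris complex that computes $R\Gamma_c(U,\cL_\rho\otimes(P\ho\omega))$ is $\Hom_{\rm cts}(C^\bullet,P)[-d]$. The differentials of $C^\bullet$ have closed images by Theorem \ref{Coad}. Finally $\Hom_{\rm cts}(-,P)$ is exact on Fr\'echet spaces by the Hahn--Banach theorem, because $P$ is spherically complete for a suitable norm.
\end{proof}

\begin{thm}\label{Irred}
Suppose that $\rho$ is clean. Then $M^i(\rho)=0$ for $i>0$. If $\rho$ is also irreducible, then $M(\rho)$ is topologically irreducible.
\end{thm}
\begin{proof}
Let $t$ be the largest index with $M^t(\rho)\neq0$, and let $Q\in\mathsf C_0$. Theorem \ref{Transfer}(b) with $\sigma=\rho^\vee$ gives
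\[B_{\rho^\vee}(\cC(Q_n,\omega))\cong R\Gamma_c\big(U,\cL_\rho\otimes C^\bullet(\fg,Q_n\ho\omega)\big)^\Delta.\]
By Lemma \ref{Serre}, this complex is exact below degree $d-t$. Its cohomology in degree $d-t$ consists of the continuous maps $M^t(\rho)\to Q_n$ that are killed by $\fg$ and by $\Delta$. These include all $D$-linear maps. Passing to the limit over $n$, we obtain an injection
\begin{equation}\label{Inject}
\Hom_D(M^t(\rho),Q)\hookrightarrow H^{d-t}T(Q).
\end{equation}

Take $Q=M^t(\rho)$. The left side is non-zero, so $t=0$ by Lemma \ref{TPhi}. Thus (\ref{Inject}) embeds $\Hom_D(M(\rho),Q)$ into $\Phi(Q)$.

Now let $\rho$ be irreducible and take $Q=M(\rho)/L$, where $L$ is a non-zero closed $G$-stable subspace. Then $\Loc(Q)|_U=0$ by Proposition \ref{Full}, so $\Phi(Q)=0$. The quotient map $M(\rho)\to Q$ is therefore zero, and $L=M(\rho)$.
\end{proof}

\subsection{Proofs of the main results}
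Let $\cO(\lambda)$ be the equivariant line bundle on $X$ with global sections $V_\lambda$. Its direct image on $\Fl_\mu$ is $\cE_\lambda$, so $M(\rho,\lambda)=M^0(\rho,\cO(\lambda))$.

Let $\Theta_\lambda$ be the translation functor that tensors with $V_\lambda$ and projects onto the generalised infinitesimal character of $V_\lambda$. It is an equivalence between the $\fg$-modules with trivial generalised infinitesimal character and those with the character of $V_\lambda$. Its inverse is defined in the same way with $V_\lambda^*$ \cite{BG}; see \cite{JLS} for the locally analytic setting. The unit and counit are built from evaluation, coevaluation and the action of $Z(\fg)$, so they are continuous and $G$-equivariant on our modules. For a $\cD_X$-module $\cN$ one has $\Theta_\lambda\cN=\cN\otimes\cO(\lambda)$ \cite{BB}. Hence
\[M(\rho,\lambda)=\Theta_\lambda M(\rho),\]
and $\Theta_\lambda$ identifies the lattices of closed $G$-stable subspaces of $M(\rho)$ and $M(\rho,\lambda)$.

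\begin{proof}[Proof of Theorem \ref{ThmB}]
By Theorem \ref{Coad}, $M(\rho,\lambda)$ is coadmissible over $D(H,K)$. The group $Z_0$ acts on it by an algebraic character, so it is coadmissible over $D(H\times Z_0,K)$. Since $H\times Z_0$ is open in $G$, it is a coadmissible $D(G,K)$-module. Its closed submodules are its closed $G$-stable subspaces. By Theorem \ref{Socle}, $L(\rho,\lambda):=\Theta_\lambda L(\rho)$ is the smallest non-zero one. This proves (a) and (b).

The infinitesimal character of $L(\rho,\lambda)$ for the full Lie algebra of $\bG$ determines $\lambda$. Translating back recovers $L(\rho)$, which determines $\rho$ by Theorem \ref{Socle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
By Proposition \ref{Clean}, $\rho$ is clean. So $M(\rho)$ is topologically irreducible by Theorem \ref{Irred}, and hence so is $\Theta_\lambda M(\rho)$. Coadmissibility is Theorem \ref{ThmB}(a).
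\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
(a) The period map of the Lubin--Tate space is surjective \cite{GH}. Thus $U=X$, every $\rho$ is clean, and the previous proof applies.

(b) For inner forms of $\GL_n$ the parameters of \cite{FS} are the semisimplifications of the classical ones \cite{HKW}. So $\rho$ has supercuspidal parameter, and Theorem \ref{ThmA} applies.
\end{proof}

\end{document}
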